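\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ot}{\tilde{O}}
\newcommand{\Test}{\textsc{Test}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}\ }

\title{Computing Minimum-Cost Rooted $k$-Connected Subgraphs\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a digraph with $n$ vertices, $m$ arcs, nonnegative arc costs and a root, we compute a cheapest subgraph in which every vertex has $k$ disjoint paths to the root. The paths may be required to be arc-disjoint or internally vertex-disjoint. The algorithm is exact and takes $\ot(k^4m+k^8n)$ expected time. For $k=1$ this is the minimum arborescence problem. To our knowledge, no near-linear algorithm was known for any $k\ge2$. The standard bounds for real costs are $\ot(kmn)$ for arcs and $O(k^2n^2m)$ for vertices [Gabow, JCSS'95, SODA'93].

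The main tool is the local cut search of Nanongkai, Saranurak and Yingchareonthawornchai and of Forster and Yang [2019], which stops at a random place and reverses the path that led there. We use it to decompose the exchange graph of a weighted matroid intersection problem. This lets us perform all $k(n-1)$ augmentations in $O(k^2\log m)$ rounds of near-linear time.

For every fixed $k$ we also obtain near-linear time algorithms for $2$-approximating the cheapest $k$-edge-connected spanning subgraph and for finding an inclusion-minimal $k$-connected spanning subgraph of a digraph. The latter gives a $(1+1/k)$-approximation of the smallest $k$-vertex-connected spanning subgraph of a digraph in almost-linear time.
\end{abstract}

\section{Introduction}

Rooted connectivity is a basic requirement in network design. A digraph is \emph{$k$-arc-connected to} a root $r$ if every other vertex has $k$ arc-disjoint paths to $r$. It is \emph{$k$-vertex-connected to} $r$ if these paths can also be chosen internally vertex-disjoint. The \emph{rooted $k$-connectivity problem} asks for a spanning subgraph of minimum cost with one of these two properties. It can be solved exactly in polynomial time, and approximation algorithms for many NP-hard design problems use it as their main subroutine.

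Throughout, the input has $n$ vertices and $m$ arcs, costs are nonnegative, and parallel arcs are allowed. The notation $\ot$ hides factors polylogarithmic in $m$.

\paragraph{Rooted $k$-Connectivity.}
The case $k=1$ is the minimum arborescence problem \cite{Edm67}, which takes $O(m+n\log n)$ time \cite{GGST86}. For larger $k$, the arc version asks for the cheapest union of $k$ arc-disjoint arborescences \cite{Edm73} and is an instance of weighted matroid intersection. Gabow \cite{Gab95a} solved it in $O(kn(m+n\log n)\log n)$ time. For integer costs, scaling saves a factor of about $\sqrt n$ (see \cite{Gab95a,GX96}). The vertex version was solved by Frank and Tardos \cite{FT89} using submodular flows, and Gabow \cite{Gab93} gave an $O(k^2n^2m)$-time algorithm. Frank \cite{Fra09} later showed that it too is a matroid intersection problem.

This leaves open whether the near-linear bound for $k=1$ extends to larger $k$. We know of no such result even for $k=2$. We show that it extends to every $k$ that is at most polylogarithmic.

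\begin{theorem}[Main Result]\label{thm:main}
There is a Las Vegas algorithm that, given a digraph with nonnegative arc costs, a root $r$ and an integer $k\ge1$, finds a minimum-cost spanning subgraph that is $k$-arc-connected to $r$, or reports that none exists. Its expected running time is
\[O(k^4m\log^2m+k^8n\log^4m).\]
The same holds for $k$-vertex-connectivity to $r$.
\end{theorem}

Costs are only added, subtracted and compared, so the bound does not depend on their magnitude. We have not optimized the powers of $k$. When $k$ is a large enough power of $n$, the earlier algorithms remain faster.

\paragraph{Cheap Spanning Subgraphs.}
Khuller and Vishkin \cite{KV94} used the arc version to $2$-approximate the cheapest $k$-edge-connected spanning subgraph in $\ot(kmn)$ time. Chalermsook et al.\ \cite{CHN22} reduced the time to $\ot((m+k^2n^{1.5})/\epsilon^2)$ at the price of ratio $2+\epsilon$. For small $k$ we improve on both.

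\begin{corollary}\label{cor:ecss}
The minimum-cost $k$-edge-connected spanning subgraph of an undirected graph, and the minimum-cost $k$-arc-connected spanning subgraph of a digraph, can be $2$-approximated in $\ot(k^4m+k^8n)$ expected time.
\end{corollary}

\paragraph{Minimal Spanning Subgraphs.}
A $k$-connected graph is \emph{minimal} if deleting any edge destroys $k$-connectivity. Minimal spanning subgraphs can be found in linear or near-linear time for strong connectivity \cite{GKRST91} and for undirected $2$-connectivity \cite{HKRT95}. For digraphs with $k\ge2$, the standard method tests the arcs one at a time and takes quadratic time.

\begin{theorem}\label{thm:minimal}
Given a $k$-arc-connected digraph and a set $E_0$ of its arcs, we can find an inclusion-minimal $k$-arc-connected spanning subgraph containing $E_0$ in $k^{O(1)}m\log^6m$ expected time. For $k$-vertex-connectivity of simple digraphs, the same can be done in $k^{O(k)}m\log^6m$ expected time.
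\end{theorem}

Finding such a subgraph is the slow step in the $O(km^2)$-time approximation algorithm of Cheriyan and Thurimella \cite{CT00}.

\begin{corollary}\label{cor:ct}
For every fixed $k\ge2$, the smallest $k$-vertex-connected spanning subgraph of a simple digraph can be $(1+1/k)$-approximated in $m^{1+o(1)}$ expected time.
\end{corollary}

\begin{table}[h]
\centering
\caption{Running times for fixed $k\ge2$, up to logarithmic factors.}
\begin{tabular}{|l|l|l|}\hline
Problem & Earlier work & This paper\\\hline
Rooted $k$-arc-connectivity & $mn$; $m\sqrt n$ with scaling \cite{Gab95a,GX96} & $m$\\
Rooted $k$-vertex-connectivity & $mn^2$ \cite{Gab93} & $m$\\
$k$-edge-connected subgraph, ratio $2$ & as in the first row \cite{KV94} & $m$\\
Minimal $k$-connected subdigraph & quadratic \cite{CT00} & $m$\\\hline
\end{tabular}
\end{table}

\paragraph{Techniques and Their Sources.}
Matroid intersection solves our problem with $k(n-1)$ shortest augmenting paths. Each augmentation stays inside one maximal \emph{tight} set, meaning a set whose cut constraint holds with equality. These sets are essentially disjoint, so many augmentations can be done in one round. To make a round fast, we must find the tight sets, and we must run Dijkstra's algorithm on an exchange graph that can have $\Omega(mn)$ arcs.

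For the first task we use the idea behind the local connectivity algorithms of Nanongkai, Saranurak and Yingchareonthawornchai \cite{NSY19}, found independently by Forster and Yang \cite{FY19} and building on Chechik et al.\ \cite{CHILP17}. A search from a seed is stopped at a random place, and the path to that place is reversed. If the seed lies in a small set with few outgoing arcs, the path probably ends outside the set, and so the reversal removes one of those arcs.

In our version the seeds come in random order and the searches stop at earlier seeds. This makes the bad event useful: a search that stops \emph{inside} the set has reached a seed whose answer is already known. We thereby find all maximal tight sets, large and small, in near-linear time (Section~\ref{sec:local}).

For the second task we use this routine to split the family of tight sets recursively into balanced parts. This gives a near-linear-size graph with the same reachabilities as the exchange graph (Section~\ref{sec:compact}). The split works for vertex cuts, where the matroid has no evident decomposition into forests.

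Several other ingredients come from earlier work. The potentials in Section~\ref{sec:main} are Frank's weight splitting \cite{Fra81}. Augmenting in rounds follows the pattern of Gabow's algorithm for the unweighted arc version \cite{Gab95a}. Compact centroid-based representations of intersecting families also go back to Gabow \cite{Gab95b}. The proof of Theorem~\ref{thm:minimal} extends the use of minimum-cost branchings by Gibbons et al.\ \cite{GKRST91}.

\section{Preliminaries}\label{sec:prelim}

We treat both versions together, using the usual vertex splitting. Discard loops and arcs leaving $r$. Call every vertex $v\ne r$ a \emph{site}. In the vertex version, give each site $v$ a \emph{gate} $v^-$ and a \emph{gate arc} $(v^-,v)$, and redirect every input arc $(u,v)$ to $(u,v^-)$. The arc version has no gates. The sites, the gates and $r$ are the \emph{nodes}.

From now on $E$ is the set of input arcs after redirection, and $c$ is their cost. Every arc of $E$ has a site as its tail. We may assume $m\ge k(n-1)$, since otherwise there is no solution.

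A \emph{region} is a set of nodes that contains a site and does not contain $r$. Two regions \emph{meet} if they share a site. An arc is \emph{inside} a set if both of its ends belong to the set.

For a digraph on the nodes, $\delta(Y)$ is the set of arcs leaving $Y$, and $d(Y)=|\delta(Y)|$. The digraph is \emph{$j$-connected} if $d(Y)\ge j$ for every region $Y$. By Menger's theorem, this means that every site has $j$ arc-disjoint paths to $r$. Thus $A\subseteq E$ is a feasible solution exactly when $A$ together with the gate arcs is $k$-connected.

In a $j$-connected digraph, a region $Y$ is \emph{tight} if $d(Y)=j$. We take $j=k$ unless another value is specified.

\begin{lemma}\label{lem:uncross}
If tight sets $X$ and $Y$ meet, then $X\cap Y$ and $X\cup Y$ are tight, and no arc joins $X\setminus Y$ and $Y\setminus X$ in either direction.
\end{lemma}
\begin{proof}
The number of such arcs is $d(X)+d(Y)-d(X\cap Y)-d(X\cup Y)$, and both $X\cap Y$ and $X\cup Y$ are regions.
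\end{proof}

Consequently, distinct maximal tight subsets of a node set $U$ do not meet. Distinct minimal tight sets, called \emph{cores}, do not meet either. If a site $v$ lies in some tight set, there is a smallest such set $T(v)$. Likewise, if an arc $e\in E$ is inside some tight set, there is a smallest such set $T(e)$. Here $e$ need not belong to the digraph.

\paragraph{Networks.}
Suppose that $A\subseteq E$ has out-degree at most $k$ at every site. The \emph{network} $N(A)$ consists of $A$, the gate arcs, and enough parallel \emph{credit arcs} from each site to $r$ to make its out-degree exactly $k$. Every arc of $N(A)$ has a site as one of its ends. A tight set with $s$ sites has at most $s+k$ gates.

Let $h(Y)$ be $k$ times the number of sites in $Y$, plus the number of gates in $Y$ whose site is not in $Y$. Let $i_A(Y)$ count the arcs of $A$ inside $Y$. In $N(A)$, every region satisfies
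\begin{equation}\label{eq:count}
d(Y)=h(Y)-i_A(Y).
\end{equation}
The function $h$ is submodular, since it is the cut function of $N(\emptyset)$.

We will reverse paths in networks. The symbols $\delta$ and $d$ always refer to the network before any reversal. A set is \emph{closed} if no arc currently leaves it. The following observation underlies \cite{CHILP17,NSY19}.

\begin{lemma}\label{lem:reverse}
Reverse $i$ directed paths, one after another. If each starts in $Y$ and ends outside $Y$, then exactly $d(Y)-i$ arcs leave $Y$ afterwards.
\end{lemma}
\begin{proof}
Each path leaves $Y$ once more often than it enters $Y$.
\end{proof}

\section{Local search for tight sets}\label{sec:local}

This section gives the subroutine on which the rest of the paper rests.

\begin{theorem}\label{thm:local}
Let $N(A)$ be $j$-connected, where $0\le j\le k$. Let $U$ be a set of non-root nodes containing $s$ sites. A Las Vegas algorithm lists all maximal tight subsets of $U$, and all cores contained in $U$, in expected time $O(k^4s\log(s+1)+|U|)$.
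\end{theorem}

If $M$ is a maximal tight subset of $U$, then
\begin{equation}\label{eq:hull}
M=\{y\in U:\text{every path from $y$ to a node outside $U$ uses an arc of }\delta(M)\}.
\end{equation}
Indeed, the right side contains $M$ and is left only by arcs of $\delta(M)$, so it is tight. Hence $\delta(M)$ determines $M$. We call $\delta(M)$ the \emph{label} of the sites of $M$.

It suffices to compute the labels. The set $M$ consists of the sites labelled $\delta(M)$, their gates in $U$, and the tails of the arcs of $\delta(M)$.

\paragraph{Algorithm.}
Order the sites of $U$ uniformly at random as $v_1,\dots,v_s$. In iteration $t$, the \emph{stop nodes} are $v_1,\dots,v_{t-1}$ and all nodes outside $U$. A \emph{search} explores the current network from a given node, scanning arcs in a fixed order. It ends as soon as it discovers a stop node, called its \emph{endpoint}. If it finishes without doing so, it is \emph{stuck}. Iteration $t$ processes $v=v_t$ as follows.

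\begin{enumerate}[itemsep=2pt]
\item Search from $v$ and reverse the path to the endpoint. Repeat until $j+1$ paths have been reversed or a search is stuck. In the latter case, let $Y$ be the set that the search visited, and say that $v$ \emph{records} this set.
\item If Step 1 got stuck, do the following while $\delta(Y)$ has an unmarked arc. Search from the head of that arc, without entering $Y$. If the search has an endpoint, mark the arc. Otherwise add the visited nodes to $Y$.
\item Undo the reversals and erase the marks. For each endpoint from Steps 1 and 2 that has a label $C$, run $\Test(v,C)$. If a test accepts, give $v$ that label. If none accepts and Step 1 got stuck, give $v$ the label $\delta(Y)$.
\end{enumerate}

The procedure $\Test(v,C)$ runs a depth-first search from $v$ in $N(A)-C$. It does not enter sites already labelled $C$, and it accepts at once if $v$ is such a site. It rejects as soon as it discovers a stop node $z$ that is not labelled $C$. It accepts if the search finishes.

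On acceptance, the test gives the label $C$ to all visited sites. On rejection, it gives the label $C$ to the visited sites that have no path to $z$ along scanned arcs.

We prove by induction on $t$ that all assigned labels are correct, and that after iteration $t$ the site $v_t$ has received its label if it has one.

\begin{lemma}\label{lem:test}
Let $C=\delta(M)$ for a maximal tight subset $M$ of $U$. Then $\Test(v,C)$ accepts if and only if $v\in M$. It labels exactly the visited sites that lie in $M$. The order in which it discovers nodes outside $M$, until it stops, depends only on $v$ and $C$.
\end{lemma}
\begin{proof}
By induction, every stop node in $M$ is already labelled $C$. So if the test rejects at $z$, then $z\notin M$. No arc of $N(A)-C$ leaves $M$, and hence no node that reaches $z$ is in $M$. In particular $v\notin M$.

Let $Q$ be the set of visited nodes with no scanned path to $z$, or of all visited nodes if the test accepts. No node of $Q$ is on the search stack. All arcs out of $Q$ in $N(A)-C$ have therefore been scanned, and they lead to sites labelled $C$. Since $Q\subseteq U$, equation~\eqref{eq:hull} gives $Q\subseteq M$. This proves the first two claims.

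For the last claim, note that an excursion of the search into $M$ discovers no node outside $M$.
\end{proof}

\begin{lemma}\label{lem:label}
Iteration $t$ labels $v$ correctly. Moreover, $v$ records a set if and only if $T(v)$ exists and contains no stop node, and the recorded set is then $T(v)$.
\end{lemma}
\begin{proof}
Suppose Step 1 gets stuck after $i\le j$ reversals. Then $Y$ is closed and contains no stop node, so $d(Y)=i$ by Lemma~\ref{lem:reverse}. Thus $i=j$ and $Y$ is tight. Its subset $T(v)$ contains no stop node, so it is closed after these $j$ reversals. It follows that $Y=T(v)$. Conversely, if $T(v)$ contains no stop node, it is closed after $j$ reversals and the next search is stuck.

During Step 2, the set $Y$ stays closed and free of stop nodes, so it stays tight. The head of a marked arc reaches a stop node and therefore never joins $Y$. In particular, at most $j$ arcs are marked.

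If $v$ is in no tight subset of $U$, then Step 1 does not get stuck and every test rejects, as required. Otherwise let $M$ be the maximal tight subset containing $v$. If some endpoint lies in $M$, it has the label $\delta(M)$ and its test accepts. By Lemma~\ref{lem:test}, no test accepts a wrong label.

Suppose finally that no endpoint lies in $M$. Then $M$ is closed after $j$ reversals, so the next search is stuck. At the end of Step 2, the head of each arc of $\delta(Y)$ reaches an endpoint. As $M$ is closed, this head is outside $M$. Since $Y\subseteq M$, we get $\delta(Y)\subseteq\delta(M)$. Both sets have size $j$, so they are equal.
\end{proof}

This also yields the cores. A core $K\subseteq U$ equals $T(v)$ for each of its sites $v$. It is therefore recorded by its earliest site, and its other sites record nothing. Any other recorded set $T(v)$ contains a core that avoids $v$, so it contains a second site that records a set. Hence the cores are exactly the recorded sets that contain only one recording site.

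\begin{lemma}\label{lem:localtime}
The algorithm runs in expected time $O(k^4s\log(s+1)+|U|)$.
\end{lemma}
\begin{proof}
A test spends $O(k^2)$ time per visited site, including comparisons of labels. A visited site of $M$ receives its label for the first time. All such visits together therefore cost $O(k^2s)$.

For the remaining work, fix $t$ and $v_t$. Let $q_t$ count the distinct non-stop sites visited in Steps 1 and 2, or visited by a test outside the set $M$ being tested. Steps 1 and 2 touch a subgraph of size $O(kq_t)$. They run $O(k)$ searches that have an endpoint, and the stuck searches visit disjoint sets. Including the updates of $\delta(Y)$, they take $O(k^2q_t)$ time. There are at most $2k+1$ endpoints, so the tests take $O(k^3q_t)$ further time.

The labels of earlier sites are determined by the input. By Lemma~\ref{lem:test}, the work counted by $q_t$ therefore depends on the random order only through adaptive questions of the form ``is this site among $v_1,\dots,v_{t-1}$?'' Each positive answer ends a search or a test, so there are at most $b=4k+2$ of them.

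The set $\{v_1,\dots,v_{t-1}\}$ is uniformly random among the other $s-1$ sites. Thus the answers for distinct sites are distributed as a prefix of a random arrangement of $t-1$ positive and $s-t$ negative answers. A given negative answer is preceded by at most $b$ positive ones with probability at most $(b+1)/t$. Hence $\mathbb E[q_t]\le1+(b+1)s/t$. Summing over $t$ proves the lemma, and with it Theorem~\ref{thm:local}.
\end{proof}

\section{A compact exchange graph}\label{sec:compact}

We next encode the sets $T(e)$ for many arcs $e$ at once. Listing them explicitly could take quadratic space.

\begin{theorem}\label{thm:compact}
Let $N(A)$ be $k$-connected, and let $U$ be a tight set with $s$ sites. Let $Q$ be a set of $q$ arcs of $E\setminus A$ inside $U$, called \emph{queries}. We can build a digraph $\Gamma$ with a source node for each $e\in Q$ and a sink node for each $f\in A$ inside $U$, such that
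\[e\text{ reaches }f\text{ in }\Gamma\quad\Longleftrightarrow\quad f\text{ is inside }T(e).\]
The size of $\Gamma$ is $O(k^3s\log m+q)$, and the expected time is $O(k^6s\log^3m+k^2q\log m)$.
\end{theorem}

A part of $\Gamma$ \emph{serves} a query if it provides exactly these reachabilities for that query. We will serve some queries directly and split the others into small groups.

\subsection{Serving queries with a common anchor}

Call $P\subseteq U$ an \emph{anchor} if $d(Y)\ge k$ whenever $P\subseteq Y\subseteq U$. A single site of $U$ is an anchor.

The set of tails of $\delta(Z)$, for a tight set $Z\subseteq U$, is also an anchor. To see this, take $k$ arc-disjoint paths from a site of $Z$ to $r$. Each uses an arc of $\delta(Z)$, so their suffixes are $k$ arc-disjoint paths from these tails to $r$.

\begin{lemma}\label{lem:anchor}
Given an anchor $P$, we can build in $O(k^2s)$ time a digraph of size $O(ks)$ that serves every query with $P\subseteq T(e)$, using three additional arcs per query.
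\end{lemma}
\begin{proof}
Reverse, one after another, $k$ paths from $P$ to nodes outside $U$. Each path exists: otherwise the set reachable from $P$ after $i<k$ reversals would be a closed subset of $U$ with $d=i$. By Lemma~\ref{lem:reverse}, a set $Y$ with $P\subseteq Y\subseteq U$ is now closed exactly when $d(Y)=k$. So if $P\subseteq T(e)$, then $T(e)$ is the set reachable from $P$ and the two ends of $e$.

Take a fresh copy of the resulting network on $U$, and add a hub with arcs to the copies of the nodes of $P$. Join each query to the hub and to the copies of its two ends. For each $f\in A$ inside $U$, add an arc to the sink $f$ from the copy of the node at which $f$ now starts. A closed set contains both ends of $f$ exactly when it contains that node.
\end{proof}

\subsection{Finding a balanced split}

The \emph{weight} of a node set is the number of queries whose tail it contains. A set is \emph{heavy} if its weight exceeds $q/(k+1)$. We first find a heavy tight set whose boundary cannot be moved inwards.

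\begin{lemma}\label{lem:split}
Suppose $q\ge1$. With $O(k\log m)$ calls to Theorem~\ref{thm:local} and $O(k^2s\log m)$ further time, we can find a heavy tight set $Z\subseteq U$ such that:
\begin{enumerate}[label=(\alph*),noitemsep]
\item every heavy tight set $Y\subseteq Z$ has $\delta(Y)=\delta(Z)$;
\item no tight set $Y$ with $Z\subsetneq Y\subseteq U$ has $\delta(Y)=\delta(Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct heavy tight sets $U=Z_0\supseteq\dots\supseteq Z_k$ and distinct arcs $a_1,\dots,a_k$. Each $Z_i$ will satisfy (b), and the arcs $a_1,\dots,a_i$ will leave every heavy tight subset of $Z_i$. Then $Z=Z_k$ has both properties.

In step $i$, consider the nodes of $Z_{i-1}$ that can reach the outside of $Z_{i-1}$ without using $a_1,\dots,a_{i-1}$. List them as $y_1,y_2,\dots$ by a backward breadth-first search. Each listed node has a \emph{parent arc}, different from $a_1,\dots,a_{i-1}$, to an earlier node or to the outside. All sites of $Z_{i-1}$ are listed, since $i-1<k$.

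By binary search, find the largest $g\ge0$ such that $Z_{i-1}\setminus\{y_1,\dots,y_g\}$ contains a heavy tight set. Let $Z_i$ be a heavy maximal tight subset of that set. The node $y_{g+1}$ exists because all sites are listed. Let $a_i$ be its parent arc. Every heavy tight subset of $Z_i$ contains $y_{g+1}$, by the choice of $g$, and so is left by $a_i$.

To check (b), let $Y$ be tight with $Z_i\subseteq Y\subseteq U$ and $\delta(Y)=\delta(Z_i)$. The arcs of $\delta(Y)$ have their tails in $Z_{i-1}$. Hence every arc leaving the tight set $Y\cup Z_{i-1}$ belongs to $\delta(Z_{i-1})$. Property (b) for $Z_{i-1}$ gives $Y\subseteq Z_{i-1}$.

If $Y$ contained one of $y_1,\dots,y_g$, the parent arc of the first such node would leave $Y$. Its tail is outside $Z_i$, contrary to $\delta(Y)=\delta(Z_i)$. So $Y$ avoids these nodes, and maximality gives $Y=Z_i$.
\end{proof}

Fix this set $Z$. Let $P$ be the set of tails of $\delta(Z)$. Form a set $S$ by choosing, for each arc of $\delta(Z)$, one end that is a site. Both $P$ and $S$ have size at most $k$. Call a family of regions \emph{connected} if the graph that joins two members when they meet is connected.

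\begin{lemma}\label{lem:balance}
Let $\mathcal W$ be a connected family of tight subsets of $U$. Suppose each member avoids $S$ and misses at least one node of $P$. Then the union $Z'$ of $\mathcal W$ is tight and has weight at most $kq/(k+1)$.
\end{lemma}
\begin{proof}
The union is tight by Lemma~\ref{lem:uncross}. If $Z'$ does not meet $Z$, the bound follows because $Z$ is heavy. So suppose they meet.

If $Z'$ contained the head of an arc of $\delta(Z)$, it would also contain the tail, by the last part of Lemma~\ref{lem:uncross}. It would then contain a site of $S$, which is impossible. So all $k$ arcs of $\delta(Z)$ leave the tight set $Z\cup Z'$. Property (b) now gives $Z'\subseteq Z$.

Consider the tight subsets of $Z$ that miss a node of $P$. By (a), none of them is heavy. Replace each member of $\mathcal W$ by an inclusion-maximal such set containing it. This gives a connected family $\mathcal K$ that covers $Z'$. It suffices to prove $|\mathcal K|\le k$.

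If two distinct members of $\mathcal K$ meet, their union is a larger tight subset of $Z$, so it contains $P$. Thus they miss disjoint subsets of $P$.

We claim that any two members of $\mathcal K$ meet. Otherwise, by connectedness, there are $W,X,W'\in\mathcal K$ such that $X$ meets both $W$ and $W'$, while $W$ and $W'$ do not meet. Choose $z\in P\setminus X$. Then $z\in W\cap W'$, so $z$ is a gate, and its only outgoing arc leaves $Z$.

The set $Y=(X\cup W)\cap W'$ is tight and contains $z$. Some site $u\in Y$ has an arc to $z$, since otherwise $d(Y\setminus\{z\})=k-1$. As $u\in W'$, we have $u\notin W$, and hence $u\in X$. The arc $(u,z)$ thus goes from $X\setminus W$ to $W\setminus X$. This contradicts Lemma~\ref{lem:uncross} and proves the claim.

The members of $\mathcal K$ therefore miss pairwise disjoint nonempty subsets of $P$. It follows that $|\mathcal K|\le|P|\le k$.
\end{proof}

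\subsection{Proof of Theorem~\ref{thm:compact}}

For a node set $B$, the set $T(e)$ avoids $B$ exactly when $e$ is inside a maximal tight subset of $U\setminus B$. One call to Theorem~\ref{thm:local} and $O(ks+q)$ further time decide this for all queries. If there are no queries, we stop. Otherwise we proceed as follows.

\begin{enumerate}[itemsep=2pt]
\item Find $Z$, $P$ and $S$ as above.
\item For each $p\in S\cap U$, serve the remaining queries with $p\in T(e)$ using the anchor $\{p\}$.
\item For each $z\in P$, list the maximal tight subsets of $U\setminus(S\cup\{z\})$. A remaining query that is inside none of the listed sets has $P\subseteq T(e)$. Serve these queries using the anchor $P$.
\item Divide the listed sets into connected components. Recurse on the union of each component, with the unserved queries whose tails it contains.
\end{enumerate}

Every query passed to a recursive call is inside the tight set of that call. So every query is eventually served, and it is attached to just one copy from Lemma~\ref{lem:anchor}. Different copies share only sink nodes. Hence $\Gamma$ has the required reachabilities.

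By Lemma~\ref{lem:balance}, the recursion has depth $O(k\log m)$. The sets at one depth share no sites and no queries. Each depth therefore adds $O(k^2s)$ nodes and arcs, apart from the three arcs per query, and takes $O(k^5s\log^2m+kq)$ expected time. \qed

\section{Minimum-cost rooted connectivity}\label{sec:main}

We now prove Theorem~\ref{thm:main}. First add to $E$, at every site, $k$ parallel \emph{padding arcs} to $r$, each costing more than all input arcs together. The new instance is feasible. Its optimum uses a padding arc exactly when the original instance is infeasible.

\subsection{Reducing to a matroid problem}

Call $A\subseteq E$ \emph{independent} if $i_A(Y)\le h(Y)-k$ for every region $Y$. The next lemma is essentially Frank's formulation \cite{Fra09}.

\begin{lemma}\label{lem:matroid}
\begin{enumerate}[label=(\alph*),noitemsep]
\item The independent sets form a matroid.
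\item Suppose $A$ has out-degree at most $k$ at every site. Then $A$ is independent if and only if $N(A)$ is $k$-connected. In that case, for $e\notin A$, the set $A+e$ is dependent if and only if $e$ is inside a tight set. Its circuit then consists of $e$ and the arcs of $A$ inside $T(e)$.
\item Some optimal solution has out-degree exactly $k$ at every site.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Arcs entering $r$ are unconstrained. For a nonempty set $F$ of other arcs, let $\rho(F)$ be the minimum of $h(Y)-k$ over regions $Y$ that have all of $F$ inside. This function is nonnegative, integral and nondecreasing. It is submodular on intersecting pairs, because regions with a common arc inside meet and $h$ is submodular. By a theorem of Edmonds \cite{Edm70}, for any such function the sets $A$ with $|F|\le\rho(F)$ for all nonempty $F\subseteq A$ form a matroid. These are our independent sets.

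(b) The first two claims follow from \eqref{eq:count}. Also, $A+e-f$ is independent exactly when $f$ is inside every tight set that has $e$ inside.

(c) Take an inclusion-minimal optimal solution, together with the gate arcs. Each solution arc with tail $u$ leaves some tight set, and so it leaves $T(u)$. Thus $u$ has out-degree at most $k$. The region $\{u\}$ gives the reverse inequality.
\end{proof}

We maintain a set $A$ and a potential $\pi$ on the sites. For an arc $e$ with tail $u$, put $w(e)=c(e)-\pi(u)$. Our invariant is:
\begin{center}
$A$ has out-degree at most $k$ at every site, and $A$ minimizes $w$ among all independent sets.
\end{center}
It holds initially with $A=\emptyset$ and $\pi=0$. By the usual optimality criterion for matroids and Lemma~\ref{lem:matroid}(b), an independent $A$ with these out-degrees minimizes $w$ if and only if:
\begin{enumerate}[label=(O\arabic*),noitemsep,leftmargin=4em]
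\item $w(f)\le0$ for all $f\in A$;
\item $w(e)\ge0$ for all $e\notin A$ that are inside no tight set;
\item $w(e)\ge w(f)$ whenever $e\notin A$, $f\in A$, and $f$ is inside $T(e)$.
\end{enumerate}

We stop when $N(A)$ has no credit arcs. Then $A$ is feasible. Every feasible $A^*$ with all out-degrees equal to $k$ is independent and satisfies
\[c(A^*)=w(A^*)+k\sum_u\pi(u)\ \ge\ w(A)+k\sum_u\pi(u)=c(A).\]
So $A$ is optimal by Lemma~\ref{lem:matroid}(c).

\subsection{One round of augmentations}

Call the maximal tight sets of $N(A)$ \emph{blocks}. Every site $v$ lies in exactly one block, since $d(\{v\})=k$. A block is \emph{active} if one of its sites has a credit arc.

The \emph{exchange graph} of a block $X$ has a node for each site of $X$, a node for each arc of $E$ with tail in $X$, and a target $\omega$. It has the following arcs, where $e\notin A$ and $f\in A$:
\begin{center}
\begin{tabular}{lll}
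$u\to e$ & of length $0$ & if $u$ is the tail of $e$;\\
$e\to f$ & of length $w(e)-w(f)$ & if $e$ is inside $X$ and $f$ is inside $T(e)$;\\
$f\to u$ & of length $0$ & if $u$ is the tail of $f$;\\
$e\to\omega$ & of length $w(e)$ & if $e$ is not inside $X$.
\end{tabular}
\end{center}
All lengths are nonnegative by (O2) and (O3). A site with a credit arc has an unused padding arc, so it can reach $\omega$.

\paragraph{Algorithm.}
\begin{enumerate}[itemsep=2pt]
\item Find the blocks. In each active block, choose a site $x$ with a credit arc.
\item In the exchange graph of each active block, compute the distances $\ell$ from $x$. Among the shortest paths to $\omega$, take one with the fewest arcs, and write it as
\[x=u_0,\ e_0,\ f_1,\ u_1,\ e_1,\ \dots,\ f_p,\ u_p,\ e_p,\ \omega.\]
Call $e_p$ the \emph{exit arc} of the block. Put $\Delta(y)=\max\{0,\ell(\omega)-\ell(y)\}$, and increase $\pi(u)$ by $\Delta(u)$ for every site $u$ of the block.
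\item Obtain $A^\circ$ from $A$ by replacing $f_1,\dots,f_p$ with $e_0,\dots,e_{p-1}$ in every active block. Let $J$ be the set of exit arcs.
\item For $j=0,\dots,k-1$, find the cores of the $j$-connected network $N(A^\circ\cup J)$. For each core, delete from $J$ one arc inside that core.
\item Set $A\gets A^\circ\cup J$.
\end{enumerate}

Adding all exit arcs raises the out-degree of each chosen site $x$ by one and leaves the other out-degrees unchanged. So all out-degrees remain at most $k$. Let $w'$ denote the weights after Step 2.

\begin{lemma}\label{lem:potential}
The set $A$ minimizes $w'$ among independent sets. On each chosen path, $w'(e_{i-1})=w'(f_i)$ for $1\le i\le p$, and $w'(e_p)=0$.
\end{lemma}
\begin{proof}
Potentials only increase, so (O1) is preserved. Each instance of (O2) or (O3) involves only arcs with tails in a single block. We may therefore consider one active block.

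For $e\notin A$ we have $w'(e)=w(e)-\Delta(e)$, because the only arc into the node $e$ comes from its tail and has length zero. For $f\in A$ we have $w'(f)\le w(f)-\Delta(f)$, because of the zero-length arc from $f$ to its tail.

Every arc $y\to y'$ of length $\lambda$ satisfies $\Delta(y)-\Delta(y')\le\lambda$. For $e\to f$ this gives $w'(e)\ge w'(f)$. For $e\to\omega$ it gives $w'(e)\ge0$. These are (O3) and (O2). Along the chosen shortest path, all of these inequalities are equalities.
\end{proof}

\begin{lemma}\label{lem:swap}
The set $A^\circ$ is independent and has the same span and the same $w'$-weight as $A$.
\end{lemma}
\begin{proof}
The weights agree by Lemma~\ref{lem:potential}. Form a bipartite graph on the added and removed arcs, joining $e$ to $f$ when $A+e-f$ is independent. If this graph has a unique perfect matching, then $A^\circ$ is independent \cite[Theorem 39.13]{Sch03}.

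The pairs $(e_{i-1},f_i)$ form a perfect matching. Every edge $(e,f)$ stays within one block and has $w'(e)\ge w'(f)$. Since the two sides have equal total weight, a perfect matching can use only edges with $w'(e)=w'(f)$.

For such an edge $(e_a,f_b)$, equality means that $\ell(f_b)=\ell(e_a)+w(e_a)-w(f_b)$. Our path has the fewest arcs among shortest paths, so $b\le a+1$. Thus $e_0$ must be matched to $f_1$, then $e_1$ to $f_2$, and so on. The matching is unique.

Finally, $A^\circ$ lies in the span of $A$ and has the same size, so their spans are equal.
\end{proof}

Each exit arc can be added to $A^\circ$ on its own, but different exit arcs may conflict. Step 4 resolves these conflicts.

\begin{lemma}\label{lem:conflict}
Step 4 is well defined and keeps at least a $1/(k+1)$ fraction of the exit arcs. Afterwards, $A^\circ\cup J$ is independent.
\end{lemma}
\begin{proof}
Assume that $N(A^\circ\cup J)$ is $j$-connected at the start of iteration $j$. This is trivial for $j=0$. Let $K$ be a core, and write $d^\circ$ for the cut function of $N(A^\circ)$. By \eqref{eq:count},
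\[j=d^\circ(K)-i_J(K).\]
Since $d^\circ(K)\ge k>j$, some exit arc is inside $K$. That arc is not spanned by $A$, so it is not spanned by $A^\circ$ either. Hence $K$ is not tight in $N(A^\circ)$. This gives $d^\circ(K)\ge k+1$, and therefore $i_J(K)\ge k+1-j$.

Distinct cores do not meet, so no arc is inside two of them. The iteration thus keeps at least a $(k-j)/(k+1-j)$ fraction of $J$. The product of these fractions over $j=0,\dots,k-1$ is $1/(k+1)$.

Every region with $d=j$ contains a core, so it loses an arc inside it. By \eqref{eq:count} its value of $d$ increases, and no value of $d$ decreases. The network is therefore $(j+1)$-connected after the iteration. At the end it is $k$-connected.
\end{proof}

Exit arcs have $w'$-weight zero. By Lemmas~\ref{lem:potential}--\ref{lem:conflict}, the new set $A$ is independent and has minimum $w'$-weight. The invariant is preserved.

\subsection{Proof of Theorem~\ref{thm:main}}

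Only the running time remains. Suppose a round starts with $t$ credit arcs. A block has at most $k$ of them, since they all leave it. So at least $t/k$ blocks are active. By Lemma~\ref{lem:conflict}, the round removes at least $t/(k(k+1))$ credit arcs. Initially $t=k(n-1)$, so there are $O(k^2\log m)$ rounds.

Steps 1 and 4 make $k+1$ calls to Theorem~\ref{thm:local}. For Step 2, apply Theorem~\ref{thm:compact} to each active block, taking as queries all arcs of $E\setminus A$ inside it. We replace the arcs $e\to f$ of the exchange graph by the resulting graph $\Gamma$, with lengths defined as follows.

Give each source or sink node $y$ of $\Gamma$ the value $\phi(y)=w(y)$. Give every other node the largest weight of a sink that it reaches, and delete the node if it reaches none. These values are found by backward searches from the sinks in decreasing order of weight, visiting each node once.

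Give an arc $y\to y'$ of $\Gamma$ the length $\phi(y)-\phi(y')$. This is nonnegative by (O3) when $y$ is a source, and by the definition of $\phi$ otherwise. Every path from $e$ to $f$ in $\Gamma$ has length exactly $w(e)-w(f)$. Dijkstra's algorithm therefore computes the required distances. It also finds the required path if we break ties by the number of visited nodes that represent arcs of $E\setminus A$.

Blocks share no sites and no queries. A round thus takes $O(k^6n\log^3m+k^2m\log m)$ expected time. Multiplying by the number of rounds gives the claimed bound. Randomness affects only the running time. \qed

\section{Spanning subgraphs}\label{sec:apps}

In this section we derive the remaining results of the introduction from Theorem~\ref{thm:main}.

\subsection{Cheap spanning subgraphs}

\begin{proof}[Proof of Corollary~\ref{cor:ecss}]
We use the standard reductions; see \cite{KV94}. For an undirected graph, replace each edge by two opposite arcs of the same cost and choose any root. An optimal undirected solution gives a rooted solution of twice its cost. Conversely, the edges underlying any rooted solution form a $k$-edge-connected graph.

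For a digraph, solve the rooted problem in the digraph and in its reverse, with the same root. Each solution costs at most the optimum, and their union is $k$-arc-connected.
\end{proof}

\subsection{Minimal spanning subgraphs}

A \emph{requirement} states that a digraph, or its reverse, is $k$-arc-connected or $k$-vertex-connected to a specified root. An arc of a digraph $H$ satisfying the requirement is \emph{critical} if deleting it violates the requirement.

We use the following integrality theorem \cite{FT89,Fra09}. In the notation of Section~\ref{sec:prelim}, consider the vectors $x\in[0,1]^E$, extended by the value $1$ on gate arcs, such that $x(\delta(Y))\ge k$ for every region $Y$. These vectors form an integral polytope.

\begin{lemma}\label{lem:omit}
Let $H$ satisfy a requirement, and let $F$ be a set of its arcs, of which $b$ are not critical. Give cost $1$ to the arcs of $F$ and cost $0$ to all other arcs. Then every minimum-cost solution omits at least $b/(k+1)$ arcs of $F$.
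\end{lemma}
\begin{proof}
Set $x=k/(k+1)$ on the non-critical arcs of $F$, and $x=1$ elsewhere. A region left by exactly $k$ arcs is left by no non-critical arc. Any other region is left by at least $k+1$ arcs. So $x$ belongs to the polytope. Its cost is $|F|-b/(k+1)$, and integrality gives the claim.
\end{proof}

This lemma also lets us find all critical arcs. Start with $F$ equal to the set of all arcs of $H$. Solve the instance of the lemma, remove the omitted arcs from $F$, and repeat until no arc of $F$ is omitted. Only non-critical arcs are removed, and each call removes at least a $1/(k+1)$ fraction of those that remain. After $O(k\log m)$ calls, $F$ is exactly the set of critical arcs.

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Being $k$-arc-connected is equivalent to $q=2$ requirements: one root, in both directions. For a simple digraph with more than $k$ vertices, being $k$-vertex-connected is equivalent to $q=2k$ requirements: any $k$ distinct roots, each in both directions. Indeed, a vertex cut of size less than $k$ misses one of the roots and violates one of its two requirements.

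Let $H$ be the current digraph, initially the input. Compute the set $F_0$ of arcs outside $E_0$ that are critical for none of the requirements. If $F_0$ is empty, then $H$ is minimal and we stop.

Otherwise, for $i=1,\dots,q$, apply Lemma~\ref{lem:omit} to $H$, the $i$th requirement and the set $F_{i-1}$. Let $F_i$ be the set of omitted arcs of $F_{i-1}$. Then $H-F_q$ contains all $q$ computed solutions, so it is $k$-connected in the required sense. Moreover, $|F_q|\ge|F_0|/(k+1)^q$. Delete $F_q$ and repeat.

Critical arcs stay critical when other arcs are deleted. Hence there are $O((k+1)^q\log m)$ repetitions. Each makes $O(qk\log m)$ calls to Theorem~\ref{thm:main}, which gives both time bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ct}]
Let $E_0$ be a smallest set of arcs in which every in-degree and out-degree is at least $k-1$. Cheriyan and Thurimella \cite{CT00} prove that every inclusion-minimal $k$-vertex-connected spanning subgraph containing $E_0$ has at most $1+1/k$ times the optimal number of arcs. The complement of $E_0$ is a maximum bipartite $b$-matching, so $E_0$ can be found with one maximum flow computation in $m^{1+o(1)}$ time \cite{CKL22}. Now apply Theorem~\ref{thm:minimal}.
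\end{proof}

\end{document}
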